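\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Examples}[Theorem]{Examples}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Chowla's conjecture in characteristic two]{Square Roots of Discriminants and Chowla's Conjecture in Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
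\subjclass[2020]{11T55; 11N37; 11T23}

\begin{abstract}
Over a finite field of odd characteristic, the M\"obius function of a polynomial is, up to sign, the quadratic character of its discriminant. Sawin and Shusterman used this to prove Chowla's conjecture on $k$-point correlations when the field is large in terms of $k$ and of its characteristic. In characteristic two the discriminant is a square. Working with its square root, we prove Chowla's conjecture in $\FF_q[T]$ for every power $q$ of two, including $q=2$, and for every $k$. The estimate saves a power and is uniform in the shifts. We deduce that the sign patterns of the Liouville function are equidistributed and that the analogue of Sarnak's conjecture holds in these rings.
\end{abstract}

\maketitle

\section{Introduction}

The paper \cite{SS} of Sawin and Shusterman deals with the correlations of the M\"obius function $\mu$ of the ring $\FF_q[T]$. Let $\cM_n$ be the set of monic polynomials of degree $n$. Chowla's conjecture \cite{Chowla}, transposed to this ring, asserts that for fixed $q$ and distinct $h_1,\ldots,h_k\in\FF_q[T]$ one has
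\begin{equation}\label{chowla}
\sum_{f\in\cM_n}\mu(f+h_1)\cdots\mu(f+h_k)=o(q^n),\qquad n\longrightarrow\infty.
\end{equation}
In \cite{SS} the conjecture is proved, with a power saving, when $q$ is a power of an odd prime $p$ and $q>p^2k^2e^2$; see also \cite{SS2}. Thus characteristic two is excluded, and the field has to grow with $k$.

The other limit, in which $n$ is fixed and $q\to\infty$, was treated in \cite{CR} for odd $q$ and in \cite{Carmon} for even $q$. For an arbitrary fixed $q$, a logarithmically averaged form of the case $k=2$ was obtained in \cite{KMT}, following Tao's theorem for the integers \cite{Tao}. We know of no earlier proof of \eqref{chowla} for a fixed even $q$ and some $k\geq2$, and of no field for which it had been proved for all $k$.

We prove that \eqref{chowla} holds for all even $q$ and all $k$. More precisely,
\begin{equation}\label{main}
\sum_{f\in\cM_n}\mu(f+h_1)\cdots\mu(f+h_k)\ \ll_{q,k}\ q^{(1-\delta_k)n},\qquad \delta_k:=\frac1{50k\cdot16^k},
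\end{equation}
uniformly in the distinct shifts $h_i$ of degree at most $n$. This is a special case of Theorem~\ref{thm}, which allows linear forms $a_if+b_i$.

The starting point has a parallel in the paper \cite{vGM} of van Geemen and Marrani. They show that in characteristic two the principal minors of a symmetric matrix become Pfaffians after a purely inseparable change of coordinates. Accordingly a discriminant such as Cayley's hyperdeterminant is a square, and the geometry is governed by its square root, of half the degree. The discriminant of a polynomial behaves similarly. The inseparable coordinates are given by
\[
F=G^2+TM^2,\qquad\text{so that}\qquad F'=M^2,
\]
and the discriminant of a monic $F$ is the square of the resultant of $F$ and $M$. In Section~\ref{secline} we write $\mu(F)$ as a product of local terms, one at infinity and one for each prime factor of $M$.

When $M$ is fixed and $G$ varies, the local term at a simple prime factor $P$ of $M$ has period $P^2$. The essential point is that it is a polynomial phase of degree at most three over $\FF_2$ on each residue class of $G$ modulo $P$. Since $G$ and $M$ have about the same degree, a bounded number of differences removes all local terms but one, as soon as $M$ has a few prime factors of moderate size. The remaining term oscillates. To supply these prime factors we replace $M$ by the square root of $(wF)'$ and average over many auxiliary polynomials $w$. This is done in Section~\ref{secproof}. The proof is self-contained and uses neither \'etale cohomology nor Weil's bound.

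Several ingredients have a history. The parity of the number of prime factors in characteristic two was determined by Swan \cite{Swan} and by Berlekamp \cite{Ber}, and we start from Berlekamp's criterion. Conrad, Conrad and Gross \cite{CCG} discovered the periodicity of $\mu$ on the values of inseparable polynomials, and in characteristic two they already used residues of differential forms for this. The idea of attacking \eqref{chowla} on sets of polynomials with a fixed derivative is that of \cite{SS}. Taking differences along divisors of a modulus goes back to \cite{HB,GR}, and we express it by the box norms of \cite{Gowers,Host}. The averaging over $w$ is a second moment argument in the manner of Tur\'an \cite{Turan}.

In Section~\ref{seccor} we derive the consequences for the Liouville function and for Sarnak's conjecture, and we explain why the method is confined to characteristic two.

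\section{The sums}

\subsection{The fields}
From now on $q$ is a power of two. We put $A:=\FF_q[T]$ and we denote by $A_n$ the additive group of polynomials of degree less than $n$. A prime is a monic irreducible polynomial, and $P^e\parallel M$ means that $P^e$ is the exact power of $P$ dividing $M$. The M\"obius function is invariant under multiplication by $\FF_q^\times$, and $\mu(0):=0$. The symbol $\EE$ denotes the average over a finite set.

For a finite field $\kappa$ of characteristic two we put
\[
\psi_\kappa(x):=(-1)^{\Tr_{\kappa/\FF_2}(x)},\qquad \psi:=\psi_{\FF_q}.
\]
One has $\psi_\kappa(x^2)=\psi_\kappa(x)$. The Hasse derivatives of $F\in A$ are defined by $F(T+X)=\sum_jF^{[j]}(T)X^j$, so $F^{[1]}=F'$. Squaring this expansion gives, for $t\in A$,
\begin{equation}\label{hasse}
(t^2)'=0,\qquad (t^2)^{[2]}=(t')^2,\qquad (t^2)^{[3]}=0.
\end{equation}

\subsection{A symplectic form on polynomials}\label{sympl}
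Each $f\in A$ can be written uniquely as $f=f_0^2+Tf_1^2$ with $f_0,f_1\in A$, and then $f'=f_1^2$. For $u=u_0^2+Tu_1^2$ one finds
\[
(uf)'=\langle u,f\rangle^2,\qquad\text{where}\qquad \langle u,f\rangle:=u_0f_1+u_1f_0.
\]
So the square root of the symmetric pairing $(uf)'$ is the standard symplectic form in the coordinates $(f_0,f_1)$. It is additive in each variable, and for $a,s\in A$ we have
\begin{equation}\label{rules}
\langle au,f\rangle=\langle u,af\rangle,\qquad \langle u,s^2f\rangle=s\langle u,f\rangle,\qquad \langle u,f+us^2\rangle=\langle u,f\rangle.
\end{equation}
For $u\neq0$ we call $\{f+us^2\colon s\in A\}$ a line with direction $u$. We will use the directions
\[
w_\gamma:=T+\gamma^2\quad(\gamma\in A),\qquad\text{for which}\qquad \langle w_\gamma,f\rangle=f_0+\gamma f_1.
\]
In the language of \cite[Sections 2.4 and 5.1]{vGM}, the polynomial $\langle w_\gamma,f\rangle$ is obtained by inverting the inseparable principal minor map in size two: it is the off-diagonal entry of the symmetric matrix with principal minors $1$, $w_\gamma$, $f'$, $f$.

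\begin{Example}[cubic polynomials]\label{cubic}
The discriminant of $F=c_0+c_1T+c_2T^2+c_3T^3$ is $(c_0c_3+c_1c_2)^2$. This is the hyperdeterminant of \cite[Example~2.1]{vGM}, restricted to symmetric tensors. Being a square, it only tells us whether $\mu(F)$ vanishes. The sign is given instead by an additive character. If $c_1=0$ and $c_0c_3\ne0$, the formulas of Section~\ref{secline} yield
\[
\mu(F)=-\psi\left(1+\frac{c_2^3}{c_0c_3^2}\right).
\]
For $q=2$ this gives $\mu(T^3+T^2+1)=-1$ and $\mu(T^3+1)=1$. The same fraction will describe the local term of an arbitrary $F$ at a simple root of $\sqrt{F'}$.
\end{Example}

\subsection{Correlations along linear forms}
Our main result, whose proof is completed in Section~\ref{secproof}, is the following.

\begin{Theorem}\label{thm}
Let $q$ be a power of two, let $k,n\geq1$, and put $\delta_k:=1/(50k\cdot16^k)$. Let $a_1,\ldots,a_k$ and $b_1,\ldots,b_k$ be elements of $\FF_q[T]$ such that the $a_i$ are non-zero, the fractions $b_i/a_i$ are distinct, and
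\[
\deg a_i\leq\frac n{300k},\qquad \deg b_i\leq n+\frac n{300k}.
\]
Then
\[
\sum_{\deg f<n}\ \prod_{i=1}^k\mu(a_if+b_i)\ \ll\ q^{(1-\delta_k)n},
\]
where the implied constant depends only on $q$ and $k$.
\end{Theorem}

\begin{Examples}
With $a_i=1$ and $b_i=T^n+h_i$ we obtain \eqref{main}. In particular, in $\FF_2[T]$,
\[
\sum_{f\in\cM_n}\mu(f)\mu(f+1)\ll 2^{(1-1/25600)n}.
\]
Taking for the $b_i$ the $2^r$ subset sums of $r$ elements of $A_n$ which are independent over $\FF_2$, we see that each Gowers norm of $\mu$ on $A_n$ decays exponentially with $n$. Indeed, the dependent $r$-tuples have proportion at most $2^rq^{-n}$.
\end{Examples}

\section{The M\"obius function along a line}\label{secline}

\subsection{A residue formula}
To a polynomial $F\in A$ with $F'=M^2\neq0$ we associate the differential form
\[
\omega_F:=\frac{T^3B_F}{M^4F}\,dT,\qquad B_F:=F^{[2]}\Big(\big(F^{[2]}\big)^2+F'F^{[3]}\Big).
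\]
For a prime $P$, let $\Res_P\omega_F\in\FF_q$ be the sum of the residues of $\omega_F$ at the roots of $P$. Recall that $F$ is squarefree if and only if it is coprime to $F'$, that is, to $M$.

\begin{Lemma}\label{formula}
Let $F$ have degree $N$, let $F'=M^2\ne0$, and assume that $F$ is coprime to $M$. Then
\[
\mu(F)=(-1)^N\,\psi\left(\binom N2+\binom N4+\Res_\infty\omega_F\right)\prod_{P\mid M}\psi(\Res_P\omega_F).
\]
\end{Lemma}

\begin{proof}
Let $x_1,\ldots,x_N$ be the roots of $F$. Following Berlekamp, put
\[
\tau_{ij}:=\frac{x_i}{x_i+x_j}\quad(i\neq j),\qquad \tau:=\sum_{i<j}\tau_{ij}.
\]
The map $x\mapsto x^q$ induces a permutation $\sigma$ of the roots, and $\mu(F)=(-1)^N\operatorname{sgn}(\sigma)$. Since $\tau_{ji}=\tau_{ij}+1$, the element $\tau^q+\tau$ is the number of inversions of $\sigma$ modulo two. Hence $\tau^2+\tau\in\FF_q$, and its trace to $\FF_2$ telescopes to $\tau^q+\tau$. Therefore
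\[
\mu(F)=(-1)^N\psi(\tau^2+\tau).
\]
The identity $x^3+(x+1)^3=x^2+x+1$ gives
\begin{equation}\label{cubes}
\sum_{i\neq j}\tau_{ij}^3=\tau^2+\tau+\binom N2.
\end{equation}

Fix $i$ and let $e_1,e_2,e_3$ be the first elementary symmetric functions of the $1/(x_i+x_j)$ with $j\neq i$. From
\[
F(x_i+X)=F'(x_i)\,X\prod_{j\neq i}\left(1+\frac X{x_i+x_j}\right)
\]
we get $e_\nu=F^{[\nu+1]}(x_i)/F'(x_i)$. By Newton's identity the third power sum is $e_1^3+e_1e_2+e_3$, so
\[
\sum_{j\colon j\neq i}\tau_{ij}^3=\frac{x_i^3B_F(x_i)}{F'(x_i)^3}+\frac{x_i^3F^{[4]}(x_i)}{F'(x_i)}.
\]
The first term on the right is the residue of $\omega_F$ at $x_i$. By Lagrange interpolation, the sum over $i$ of the second term is the coefficient of $T^{N-1}$ in $T^3F^{[4]}$ divided by the leading coefficient of $F$, which is $\binom N4$. Together with \eqref{cubes} this gives
\[
\tau^2+\tau=\binom N2+\binom N4+\sum_i\Res_{x_i}\omega_F.
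\]
The other poles of $\omega_F$ lie at the roots of $M$ and at infinity, and the residue theorem finishes the proof.
\end{proof}

\subsection{The local terms}
We now examine how these residues change when a square is added to $F$. By \eqref{hasse} this leaves $M$ and $F^{[3]}$ unchanged, and
\begin{equation}\label{Bshift}
B_{F+t^2}=\Big(F^{[2]}+(t')^2\Big)\Big(\big(F^{[2]}\big)^2+(t')^4+F'F^{[3]}\Big).
\end{equation}

\begin{Lemma}\label{local}
Let $F'=M^2\neq0$.
\begin{enumerate}
\item Suppose that $P^e\parallel M$ with $e\geq1$ and that $P\nmid F$. Then all additive differences of order four of the function $t\mapsto\Res_P\omega_{F+t^2}$ on the group $P^eA$ vanish.
\item Suppose that $P\parallel M$ and $P\nmid F$. Let $x$ be a root of $P$, let $\kappa:=\FF_q(x)$, and put $c_j:=F^{[j]}(x)$. Then $c_3=M'(x)^2\neq0$ and
\[
\psi(\Res_P\omega_F)=\psi_\kappa\left(\frac{c_2^3}{c_0c_3^2}\right).
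\]
\item If $\deg F+2\deg t\leq4\deg M$, then $F+t^2$ has the same degree as $F$, and $\Res_\infty\omega_{F+t^2}=\Res_\infty\omega_F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The residue is an additive function of the class of $B_{F+t^2}/(F+t^2)$ modulo $P^{4e}$. For $t\in P^eA$ we have
\[
\frac1{F+t^2}\equiv\frac1F+\frac{t^2}{F^2}\pmod{P^{4e}}.
\]
By \eqref{Bshift}, this class is thus a product of three factors, each of which is a constant plus an additive function of $t$. Four differences annihilate such a product.

(2) Put $X:=T-x$, so that $F=\sum_jc_jX^j$. From $F'=M^2$ we get $c_1=0$ and $c_3=M'(x)^2$. Modulo $X^4$,
\[
F'\equiv c_3X^2,\qquad F^{[2]}\equiv c_2+c_3X,\qquad F^{[3]}\equiv c_3,\qquad F\equiv c_0+X^2(c_2+c_3X).
\]
Hence, still modulo $X^4$,
\[
\big(F^{[2]}\big)^2+F'F^{[3]}\equiv c_2^2,\qquad \frac{F^{[2]}}F\equiv\frac{c_2}{c_0}+\frac{c_3}{c_0}X+\frac{c_2^2}{c_0^2}X^2.
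\]
Moreover $M^4=c_3^2X^4(1+O(X^4))$ and $T^3=x^3+x^2X+xX^2+X^3$. It follows that
\[
\Res_x\omega_F=\frac{c_2^2}{c_3^2}\left(\frac{c_2}{c_0}+\frac{xc_3}{c_0}+\frac{x^2c_2^2}{c_0^2}\right)=\frac{c_2^3}{c_0c_3^2}+\xi+\xi^2,\qquad \xi:=\frac{xc_2^2}{c_0c_3}.
\]
Now $\Res_P\omega_F$ is the trace from $\kappa$ to $\FF_q$ of this element, and $\psi_\kappa(\xi+\xi^2)=1$.

(3) We may assume $t\ne0$. Let $N:=\deg F$ and $e:=\deg t$. As $2\deg M\leq N-1$, the hypothesis gives $2e<N$, so the degree is unchanged. Since $\deg F^{[j]}\leq N-j$, formula \eqref{Bshift} shows that
\[
\deg B_F\leq3N-6,\qquad \deg(B_{F+t^2}-B_F)\leq2N+2e-6.
\]
Thus the rational function $B_{F+t^2}/(F+t^2)-B_F/F$ has degree at most $N+2e-6$. So $(\omega_{F+t^2}-\omega_F)/dT$ has degree at most $N+2e-3-4\deg M\leq-3$, and the form $\omega_{F+t^2}-\omega_F$ is regular at infinity.
\end{proof}

\subsection{A factorization on lines}
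For a real valued function $\phi$ on an $\FF_2$-vector space we write
\[
\Delta_t\phi(s):=\phi(s)\phi(s+t).
\]
These operators commute with each other and respect products. For a finite field $\kappa$ of characteristic two we define
\[
K_\kappa\colon\ \kappa\times\kappa\longrightarrow\{0,\pm1\},\qquad K_\kappa(y,z):=\begin{cases}\psi_\kappa(z^3/y)&\text{if }y\neq0,\\0&\text{if }y=0.\end{cases}
\]

\begin{Proposition}\label{prop}
Let $u,F\in A$ with $M:=\langle u,F\rangle\neq0$. Suppose that $M=RD$, where $R$ is squarefree and coprime to $uD$. Let $L\geq1$ satisfy
\begin{equation}\label{degcond}
2L+3\deg u+\deg F\leq4\deg M.
\end{equation}
Then there are functions $\chi$, $\theta$ and $\phi_P$ on $A$ such that
\[
\mu(F+us^2)=\chi(s)\,\theta(s)\prod_{P\mid R}\phi_P(s)\qquad\text{for all }s\in A_L,
\]
and such that:
\begin{enumerate}
\item $\chi$ takes values in $\{0,\pm1\}$ and is periodic modulo $D$;
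\item $\theta$ takes values in $\{\pm1\}$, and $\Delta_{t_1}\Delta_{t_2}\Delta_{t_3}\Delta_{t_4}\theta=1$ for all $t_1,\ldots,t_4\in DA$;
\item $\phi_P(s)=K_\kappa(\iota_P(s\bmod P^2))$, where $\kappa=A/P$ and $\iota_P\colon A/P^2\to\kappa\times\kappa$ is an affine bijection of $\FF_2$-vector spaces.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first reduce to the direction $1$. Write $u=v^2v_1v_2$, where $v_1v_2$ is monic and squarefree and $v_1=\gcd(v_1v_2,F)$. For all $s$, the polynomial $F_s:=F+us^2$ is divisible by $v_1$ and coprime to $v_2$. Put
\[
G_s:=\frac{v_2F_s}{v_1}=\frac{uF_s}{(vv_1)^2}=G_0+(vv_2s)^2.
\]
Then
\begin{equation}\label{reduce}
\mu(F_s)=\begin{cases}\mu(v_1v_2)\,\mu(G_s)&\text{if }\gcd(v_1,F_s/v_1)=1,\\0&\text{otherwise.}\end{cases}
\end{equation}
Differentiating gives $M^2=(vv_1)^2G_s'$. Since $R$ is coprime to $u$, it follows that $vv_1$ divides $D$ and that
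\[
G_s'=(R\tilde D)^2,\qquad \tilde D:=D/(vv_1).
\]
The condition in \eqref{reduce} depends only on $s$ modulo $v_1$, hence only on $s$ modulo $D$.

For non-zero $s\in A_L$, the inequality \eqref{degcond} gives
\[
\deg G_0+2\deg(vv_2s)=3\deg u+\deg F+2\deg s-4\deg(vv_1)\leq4\deg(R\tilde D).
\]
By Lemma~\ref{local}(3), the factor in front of the product in Lemma~\ref{formula}, for the polynomial $G_s$, is a sign $\varepsilon$ independent of $s\in A_L$.

Let $\chi(s):=\varepsilon\mu(v_1v_2)$ if $\gcd(v_1,F_s/v_1)=1$ and $\gcd(G_s,\tilde D)=1$, and let $\chi(s):=0$ otherwise. This function satisfies (1). Next put
\[
\theta(s):=\prod_{P\mid\tilde D,\ P\nmid G_s}\psi(\Res_P\omega_{G_s}).
\]
On a residue class of $s$ modulo $D$ the set of primes in this product is constant. If such a prime has exponent $e$ in $R\tilde D$, then $P^e\mid D$, because $R$ is coprime to $D$. So (2) follows from Lemma~\ref{local}(1).

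Finally let $P\mid R$, so $P\parallel R\tilde D$, and let $x\in\kappa=A/P$ be the class of $T$. The element $c_3:=G_s^{[3]}(x)=(R\tilde D)'(x)^2$ is non-zero and independent of $s$. With $t:=vv_2s$ we define
\[
\iota_P(s):=\Big(c_3^2\,G_s(x),\ G_s^{[2]}(x)\Big)=\Big(c_3^2\big(G_0(x)+t(x)^2\big),\ G_0^{[2]}(x)+t'(x)^2\Big).
\]
Multiplication by $vv_2$ is bijective on $A/P^2$. The map $t\mapsto(t(x),t'(x))$ is an additive bijection from $A/P^2$ to $\kappa\times\kappa$, since $P$ is separable. Hence $\iota_P$ is an affine bijection, and we define $\phi_P$ by (3).

If $G_s$ is not coprime to $R\tilde D$, both sides of the asserted identity are zero. Otherwise the identity follows from \eqref{reduce}, Lemma~\ref{formula} and Lemma~\ref{local}(2).
\end{proof}

\section{The proof of Theorem~\ref{thm}}\label{secproof}

\subsection{Iterated differences}
Let $\Gamma$ be a finite $\FF_2$-vector space, with subspaces $H_1,\ldots,H_r$, where $r\ge1$. For $\phi\colon\Gamma\to\RR$ we put
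\[
U(\phi;H_1,\ldots,H_r):=\EE_{t_1\in H_1}\cdots\EE_{t_r\in H_r}\ \EE_{s\in\Gamma}\ \Delta_{t_1}\cdots\Delta_{t_r}\phi(s).
\]
This does not depend on the order of the $H_j$. If all $H_j$ are equal to $\Gamma$ we write $U_r(\phi)$. It is the $2^r$-th power of a Gowers norm, and it is invariant under affine bijections. The next lemma is standard.

\begin{Lemma}\label{box}
\begin{enumerate}
\item The number $U(\phi;H_1,\ldots,H_r)$ does not decrease when the $H_j$ are replaced by smaller subspaces.
\item If $\chi_j\colon\Gamma\to[-1,1]$ is invariant under translation by $H_j$, for $j=1,\ldots,r$, then
\[
\Big|\EE_{s\in\Gamma}\phi(s)\chi_1(s)\cdots\chi_r(s)\Big|^{2^r}\leq U(\phi;H_1,\ldots,H_r).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\pi_H$ be the orthogonal projection onto the $H$-invariant functions, for the norm $\|\Phi\|^2=\EE\Phi^2$. Then $\EE_{t\in H}\EE_s\Delta_t\Phi(s)=\|\pi_H\Phi\|^2$, which does not decrease when $H$ shrinks. Taking $\Phi=\Delta_{t_1}\cdots\Delta_{t_{r-1}}\phi$ and using the symmetry in the $H_j$ gives (1).

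For (2), put $\Phi:=\phi\chi_1\cdots\chi_{r-1}$. By the Cauchy--Schwarz inequality,
\[
|\EE\Phi\chi_r|^2\leq\|\pi_{H_r}\Phi\|^2=\EE_{t\in H_r}\EE_{s\in\Gamma}\ \Delta_t\phi(s)\prod_{j<r}\Delta_t\chi_j(s).
\]
For $r=1$ this is the assertion. For $r>1$ we raise it to the power $2^{r-1}$, use convexity, and apply the induction hypothesis to $\Delta_t\phi$ and the $H_j$-invariant functions $\Delta_t\chi_j$.
\end{proof}

\begin{Lemma}\label{Knorm}
For $r\geq3$ and every finite field $\kappa$ of characteristic two, $U_r(K_\kappa)\leq2^r/|\kappa|$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{box}(1) we may restrict the increments to be of the form $(\eta_1,0),\ldots,(\eta_{r-2},0)$, $(0,\zeta_1)$, $(0,\zeta_2)$. The $\eta_j$ are linearly dependent over $\FF_2$ with probability at most $2^{r-2}/|\kappa|$.

Suppose that they are independent, let $V$ be their span, and fix $y\in\kappa$. After the first $r-2$ differences we obtain the zero function of $z$ if $y\in V$, and otherwise we obtain
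\[
z\longmapsto\psi_\kappa(cz^3),\qquad c:=\sum_{\eta\in V}\frac1{y+\eta}=\frac{Q'(y)}{Q(y)},\qquad Q(X):=\prod_{\eta\in V}(X+\eta).
\]
The polynomial $Q$ is additive and separable, so $Q'$ is a non-zero constant and $c\neq0$. The last two differences give
\[
\psi_\kappa\big(c\zeta_1^2\zeta_2+c\zeta_1\zeta_2^2\big)=\psi_\kappa\big((c^2\zeta_1^4+c\zeta_1)\zeta_2^2\big).
\]
The average over $\zeta_2$ is zero unless $c^2\zeta_1^4=c\zeta_1$, which holds for at most four values of $\zeta_1$. Hence $U_r(K_\kappa)\leq(2^{r-2}+4)/|\kappa|\leq2^r/|\kappa|$.
\end{proof}

\subsection{Cancellation on a segment}\label{segments}
We take up the notation of Theorem~\ref{thm}. We may assume that $n$ is large in terms of $q$ and $k$. Put
\[
\Pi(f):=\prod_{i=1}^k\mu(a_if+b_i),
\]
\[
m:=\left\lfloor\frac n2\right\rfloor,\qquad \ell:=\left\lfloor\frac n{300k}\right\rfloor,\qquad d:=12\ell,\qquad L:=m-7\ell,\qquad r:=4k+1.
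\]
Then $\deg a_i\leq\ell$ and $\deg(a_if+b_i)\leq n+\ell$ for $f\in A_n$. Moreover $12kd\leq m$, and so $6kd\leq L$.

For $\gamma\in A_\ell$ we have $\deg w_\gamma\leq2\ell$. Using \eqref{rules}, we define
\begin{equation}\label{Mi}
M_{i,\gamma}(f):=\langle a_iw_\gamma,\,a_if+b_i\rangle=a_i(f_0+\gamma f_1)+\langle w_\gamma,a_ib_i\rangle.
\end{equation}
Its square is the derivative of a polynomial of degree at most $n+4\ell$, so
\begin{equation}\label{degM}
\deg M_{i,\gamma}(f)\leq m+2\ell.
\end{equation}
For $2\le i\le k$ the combination
\begin{equation}\label{Ei}
E_{i,\gamma}:=a_iM_{1,\gamma}(f)+a_1M_{i,\gamma}(f)=\big\langle w_\gamma,\ a_1a_i(a_ib_1+a_1b_i)\big\rangle
\end{equation}
is independent of $f$ and has degree at most $n$. The polynomial $a_1a_i(a_ib_1+a_1b_i)$ is non-zero by hypothesis. If we write it as $g_0^2+Tg_1^2$, then $E_{i,\gamma}=g_0+\gamma g_1$, which vanishes for at most one $\gamma$. Hence
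\[
\cG:=\{\gamma\in A_\ell\colon E_{2,\gamma}\cdots E_{k,\gamma}\neq0\}\qquad\text{satisfies}\qquad |\cG|\geq q^\ell-k.
\]

For $\gamma\in\cG$, let $\cT_\gamma$ be the set of arrays $(P_{ij})$, with $1\leq i\leq k$ and $1\leq j\leq3$, of $3k$ distinct primes of degree $d$ which do not divide $E_{2,\gamma}\cdots E_{k,\gamma}$. We say that such an array is \emph{adapted} to $f$ if
\[
P_{ij}\parallel M_{i,\gamma}(f)\qquad\text{for all }i,j.
\]
The map $s\mapsto w_\gamma s^2$ is an injective homomorphism from $A_L$ to $A_n$. The cosets of its image will be called $\gamma$-segments. By \eqref{rules}, each $M_{i,\gamma}$ is constant on every $\gamma$-segment.

\begin{Lemma}\label{segment}
Let $\gamma\in\cG$ and $f\in A_n$. Suppose that some array in $\cT_\gamma$ is adapted to $f$, and that $\deg M_{i,\gamma}(f)>m-\ell$ for all $i$. Then
\[
\Big|\EE_{s\in A_L}\Pi(f+w_\gamma s^2)\Big|\leq2q^{-d/2^r}.
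\]
\end{Lemma}

\begin{proof}
Let $(P_{ij})$ be adapted to $f$. Put $u_i:=a_iw_\gamma$ and $R_i:=P_{i1}P_{i2}P_{i3}$, and write $M_{i,\gamma}(f)=R_iD_i$. As $\deg u_i\leq3\ell<d$, the squarefree polynomial $R_i$ is coprime to $u_iD_i$. Also
\[
2L+3\deg u_i+\deg(a_if+b_i)\leq4m-4\ell+1\leq4\deg M_{i,\gamma}(f).
\]
So Proposition~\ref{prop} applies to each factor of $\Pi$ and gives
\[
\Pi(f+w_\gamma s^2)=\prod_{i=1}^k\Big(\chi_i(s)\,\theta_i(s)\prod_{j=1}^3\phi_{P_{ij}}(s)\Big),\qquad s\in A_L.
\]
We single out the prime $P:=P_{11}$. Let $\chi_0$ be the product of all $\phi_{P_{ij}}$ other than $\phi_P$. It is periodic modulo $D_0:=(R_1\cdots R_k/P)^2$. Thus $\chi_i$ is invariant under
\[
H_i:=D_iA\cap A_L,\qquad i=0,1,\ldots,k.
\]

We claim that each $H_i$ maps onto $A/P^2$. Clearly $P$ divides neither $D_0$ nor $D_1$. If it divided $D_i$ for some $i\geq2$, it would divide $E_{i,\gamma}$ by \eqref{Ei}, which is excluded. Furthermore $\deg D_0=6kd-2d\leq L-2d$, and by \eqref{degM}
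\[
\deg D_i\leq m+2\ell-3d\leq L-2d,\qquad i=1,\ldots,k.
\]
Hence $H_i$ contains $D_iA_{2d}$, which is a complete set of residues modulo $P^2$. This proves the claim.

Now apply Lemma~\ref{box}(2) to the function $\phi_P\theta_1\cdots\theta_k$ on $A_L$ and to the list of $r$ subspaces consisting of $H_0$ and four copies of each of $H_1,\ldots,H_k$. We attach $\chi_i$ to one copy of $H_i$ and the constant function $1$ to the other copies. By Proposition~\ref{prop}(2), the $r$ differences turn each $\theta_i$ into $1$, so only $\phi_P$ contributes. By the claim, $s$ and the $r$ increments are independent and uniformly distributed modulo $P^2$. Proposition~\ref{prop}(3) and Lemma~\ref{Knorm} therefore give
\[
\Big|\EE_{s\in A_L}\Pi(f+w_\gamma s^2)\Big|^{2^r}\leq U_r(K_{A/P})\leq2^rq^{-d}.\qedhere
\]
\end{proof}

\subsection{Averaging over the directions}
For a given $\gamma$, most segments have no adapted array. We show that, as $\gamma$ varies, the segments which do have one cover $A_n$ almost evenly when suitably weighted. Let $\rho:=q^{-d}(1-q^{-d})$. This is the probability that a random class modulo $P^2$ is divisible exactly once by a given prime $P$ of degree $d$. For $\gamma\in\cG$ we define
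\[
W_\gamma(f):=\frac{\#\{\text{arrays in $\cT_\gamma$ adapted to $f$}\}}{|\cT_\gamma|\,\rho^{3k}}.
\]
This function is constant on $\gamma$-segments.

\begin{Lemma}\label{weights}
For distinct $\gamma,\tilde\gamma\in\cG$ one has
\[
0\leq W_\gamma\leq(6n)^{3k},\qquad \EE_{f\in A_n}W_\gamma(f)=1,\qquad \EE_{f\in A_n}W_\gamma(f)W_{\tilde\gamma}(f)=1.
\]
\end{Lemma}

\begin{proof}
There are at least $q^d/(2d)$ primes of degree $d$, and at most $kn/d$ of them are excluded. As $n$ is large, $|\cT_\gamma|\geq(q^d/(3d))^{3k}$, and so $|\cT_\gamma|\rho^{3k}\geq(6d)^{-3k}$. If there is an array adapted to $f$, the $M_{i,\gamma}(f)$ are non-zero and of degree at most $n$, so there are at most $(n/d)^{3k}$ such arrays. This gives the first assertion.

Fix an array in $\cT_\gamma$ and one in $\cT_{\tilde\gamma}$. Let $Q$ be the product of the squares of the distinct primes occurring in at least one of them. Then $\deg Q\leq12kd\leq m$. When $f$ is uniform in $A_n$, the pair $(f_0,f_1)$ is uniform in $A_{n-m}\times A_m$, hence uniform modulo $Q$. The polynomials $\gamma-\tilde\gamma$ and $a_i$ are non-zero of degree less than $d$, so they are invertible modulo $Q$. In particular
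\[
f_0+\gamma f_1\qquad\text{and}\qquad f_0+\tilde\gamma f_1
\]
are independent and uniform modulo $Q$. By \eqref{Mi}, whether the first array is adapted to $f$ depends only on the first of these classes, and similarly for the second array. By the Chinese remainder theorem each of these events has probability $\rho^{3k}$, and the two events are independent. Summing over the arrays gives the two remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $W:=\EE_{\gamma\in\cG}W_\gamma$. By Lemma~\ref{weights}, the functions $W_\gamma-1$ are pairwise orthogonal and each has mean square at most $(6n)^{3k}$. Since $|\Pi|\leq1$, it follows that
\begin{equation}\label{insert}
\Big|\EE_{f\in A_n}\Pi(f)-\EE_{f\in A_n}W(f)\Pi(f)\Big|\leq\Big(\EE_{f\in A_n}(W(f)-1)^2\Big)^{1/2}\leq\left(\frac{(6n)^{3k}}{q^\ell-k}\right)^{1/2}.
\end{equation}

Fix $\gamma\in\cG$ and split $A_n$ into $\gamma$-segments. Call a segment exceptional if $\deg M_{i,\gamma}\leq m-\ell$ on it for some $i$, the value $M_{i,\gamma}=0$ included. For fixed $f_1$ the map $f_0\mapsto M_{i,\gamma}(f)$ is injective, and $f_0$ takes at least $q^m$ values. So the exceptional segments make up a proportion at most $kq^{1-\ell}$ of $A_n$. On every other segment, either $W_\gamma$ is zero or Lemma~\ref{segment} applies. As $W_\gamma$ is non-negative, constant on segments and of mean one, we get
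\[
\Big|\EE_{f\in A_n}W_\gamma(f)\Pi(f)\Big|\leq k(6n)^{3k}q^{1-\ell}+2q^{-d/2^r}.
\]
We average this over $\gamma$ and combine it with \eqref{insert}. Since $d/2^r=6\ell/16^k\leq3\ell/8$, the term $2q^{-d/2^r}$ dominates the other two for large $n$. Finally $6\ell/16^k\geq\delta_kn-1$. Hence $\EE_{f\in A_n}\Pi(f)\ll q^{-\delta_kn}$, as required.
\end{proof}

\section{From correlations to sign patterns}\label{seccor}

\subsection{The Liouville function}
Let $\lambda$ be the completely multiplicative function on non-zero polynomials which is $1$ on constants and $-1$ on primes. Chowla's conjecture is also stated for $\lambda$, or with some of the factors $\mu$ squared. These versions follow from the uniformity in Theorem~\ref{thm}.

\begin{Corollary}\label{mixed}
For every $k\geq1$ there is an $\eta_k>0$ with the following property. Let $\nu_1,\ldots,\nu_k\in\{\mu,\lambda,\mu^2\}$, not all equal to $\mu^2$, and let $h_1,\ldots,h_k\in A_n$ be distinct. Then
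\[
\sum_{f\in\cM_n}\nu_1(f+h_1)\cdots\nu_k(f+h_k)\ll_{q,k}q^{(1-\eta_k)n}.
\]
In particular, $(\lambda(f+h_1),\ldots,\lambda(f+h_k))$ takes each value in $\{\pm1\}^k$ for $2^{-k}q^n+O_{q,k}(q^{(1-\eta_k)n})$ polynomials $f\in\cM_n$.
\end{Corollary}

\begin{proof}
For $F\neq0$ we have the following sums over monic polynomials $g$:
\[
\lambda(F)=\sum_{g^2\mid F}\mu(F/g^2),\qquad \mu^2(F)=\sum_{g^2\mid F}\mu(g).
\]
We regard $\mu(F)$ as such a sum with the single term $g=1$. Put $\eta:=\delta_k/(1000k^2)$ and truncate each sum to $\deg g\leq\eta n$. This affects only the $f$ for which some $f+h_i$ is divisible by the square of a polynomial of degree greater than $\eta n$, and there are $O(q^{(1-\eta)n})$ of these. Each truncated sum is bounded by the number of divisors of $f+h_i$, which is $O_\epsilon(q^{\epsilon n})$ for every $\epsilon>0$. So the truncation costs $O(q^{(1-\eta/2)n})$.

There remain $O(q^{k\eta n})$ tuples $(g_1,\ldots,g_k)$. Fix one, and let $Q$ be the least common multiple of the $g_i^2$, so $\deg Q\leq2k\eta n$. The $f\in\cM_n$ with $g_i^2\mid f+h_i$ for all $i$, if there are any, are the polynomials $f_*+Qs$ with $s\in A_{n-\deg Q}$, for some $f_*\in\cM_n$. Then
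\[
\frac{f+h_i}{g_i^2}=a_is+b_i,\qquad a_i:=\frac Q{g_i^2},\qquad b_i:=\frac{f_*+h_i}{g_i^2}.
\]
The fractions $b_i/a_i=(f_*+h_i)/Q$ are distinct, and $\deg Q\leq(n-\deg Q)/(300k)$. Hence Theorem~\ref{thm}, applied to the forms with $\nu_i\ne\mu^2$, bounds the contribution of this tuple by $O(q^{(1-\delta_k)n})$. As $k\eta\leq\delta_k/2$, the estimate follows with $\eta_k:=\eta/2$.

For the last statement, expand $\prod_i(1\pm\lambda(f+h_i))/2$ and note that $\eta_k$ decreases with $k$.
\end{proof}

\subsection{Deterministic functions}
A bounded function $\xi\colon A\to\CC$ is called deterministic if, for every $\epsilon>0$, the vectors $(\xi(f+h))_{h\in A_H}$ with $f\in A$ can be covered by $\exp(o(q^H))$ balls of radius $\epsilon$ in the supremum norm, as $H\to\infty$. This holds for a continuous function evaluated along an orbit of an action of $A$, with zero topological entropy, on a compact metric space. We obtain the analogue of Sarnak's conjecture \cite{Sarnak} by the usual deduction from Chowla's conjecture, which needs all $k$ over one and the same field.

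\begin{Corollary}
If $\xi$ is deterministic, then $\sum_{f\in\cM_n}\mu(f)\xi(f)=o(q^n)$ as $n\to\infty$.
\end{Corollary}

\begin{proof}
We may assume that $\xi$ takes values in $[-1,1]$. Fix $\epsilon>0$ and $H$, put $N:=q^H$, and let $c\in[-1,1]^{A_H}$. We use the identity $e^{t\mu}=1+\mu^2(\cosh t-1)+\mu\sinh t$. After multiplying out, the terms containing a factor $\mu$ have mean $o(1)$ by Corollary~\ref{mixed}, so
\[
\limsup_{n\to\infty}\ \EE_{f\in\cM_n}\exp\Big(\pm\epsilon\sum_{h\in A_H}c_h\mu(f+h)\Big)\leq\prod_{h\in A_H}\cosh(\epsilon c_h)\leq e^{\epsilon^2N/2}.
\]
By Markov's inequality, $|\sum_hc_h\mu(f+h)|>\epsilon N$ holds for a proportion at most $2e^{-\epsilon^2N/2}+o(1)$ of the $f\in\cM_n$. For large $H$, the vectors $(\xi(f+h))_h$ lie within $\epsilon$ of at most $e^{\epsilon^2N/4}$ such vectors $c$. Since $\cM_n$ is invariant under translation by $A_H$ for $n\geq H$, we conclude that
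\[
\limsup_{n\to\infty}\Big|\EE_{f\in\cM_n}\mu(f)\xi(f)\Big|\leq2\epsilon+2e^{-\epsilon^2N/4}.
\]
Now let $H\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{Remark}
The passage to the square root is what removes every condition on the size of the field. In characteristic $p$, the polynomials of degree $n$ with a given derivative depend on about $n/p$ parameters. For odd $p$, the M\"obius function on this set is governed by a modulus of degree about $n$, which is much longer than the range of summation, and the treatment of this short sum in \cite{SS} requires $q$ to be large. For $p=2$ the local terms are attached to $\sqrt{F'}$, whose degree matches the number of parameters. Removing a small factor from it already leaves room for the differences in Lemma~\ref{segment}. Moreover, the square roots in two directions are independent linear forms in $(f_0,f_1)$, which gives Lemma~\ref{weights}.

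Our argument therefore says nothing new about odd $q$. Nor does it give the twin prime asymptotic in characteristic two, since the deduction in \cite{SS} needs correlations with much larger coefficients $a_i$ than Theorem~\ref{thm} allows.
\end{Remark}

\end{document}
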